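\documentclass{amsart}
\usepackage{amssymb}

\title{Vanishing theorems for Nil groups in algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\aV}{\mathcal{V}}
\newcommand{\aW}{\mathcal{W}}
\newcommand{\aZ}{\mathcal{Z}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\Lot}{\otimes^{L}}
\newcommand{\term}[1]{\textit{#1}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\hd}{hd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conv}{Convention}

\begin{document}

\begin{abstract}
We prove that the Nil groups of Bass, Farrell, and Waldhausen vanish in
all degrees for the integral group ring of every group of finite
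homological dimension. No coherence or curvature hypothesis is needed.
It follows that $K$-theory has Mayer-Vietoris sequences for all
amalgamated products and HNN extensions along such groups, and that the
Whitehead group vanishes for every group assembled from the trivial
group by these operations. The vanishing theorem extends to algebras of
finite Hochschild dimension. We show by an example that it does not
extend to all rings of finite global dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic way to compute the algebraic $K$-theory of an infinite group is
to cut the group into simpler pieces. Reassembling the answer introduces
error terms, the Nil groups. For a ring $R$ and an $R$-bimodule $M$ with
tensor algebra $T_R(M)$, these are defined by the splitting
\[
K_n(T_R(M))\cong K_n(R)\oplus NK_n(R;M).
\]
The case $M=R$ gives Bass' groups $NK_n(R)$, which appear in the
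$K$-theory of $G\times\bZ$ \cite{BHS}. Twisting $M$ by an automorphism
gives the groups that appear for $G\rtimes\bZ$ \cite{FH}. Bimodules over
$R\times R$ give Waldhausen's groups, which measure the failure of the
Mayer-Vietoris sequence for amalgamated products and HNN extensions
\cite{Wald}.

Waldhausen proved that the Nil groups vanish when $R$ is regular
coherent, and deduced the vanishing of the Whitehead groups of Haken
$3$-manifolds. Coherence is a severe restriction: it already fails for
the group ring of a product of two free groups of rank two. Vogel
conjectured that it is unnecessary, and that the Nil groups vanish for a
class of rings containing all rings of finite weak global dimension; see
\cite{Bihler}. For group rings of torsion-free groups, vanishing is also
predicted by the Farrell-Jones conjecture \cite{FJ}. Geometric methods
have verified this prediction for many groups, including hyperbolic
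groups \cite{BLR} and CAT(0) groups \cite{Wegner}. Bartels and L\"uck
\cite{BL} obtained Mayer-Vietoris sequences for arbitrary groups by
passing to Weibel's homotopy $K$-theory $KH$ \cite{Weibel}, which
discards the Nil groups. To our knowledge, the vanishing problem itself
has remained open even for groups with a finite two-dimensional
classifying space.

In this paper we solve it for all groups of finite homological
dimension. Throughout, $K$ denotes non-connective $K$-theory and
$\Lambda$ denotes a commutative regular noetherian ring of finite Krull
dimension, such as $\bZ$ or a field. We write $\hd_\Lambda G$ for the
flat dimension of $\Lambda$ over $\Lambda G$. This is finite whenever
$G$ has a finite-dimensional classifying space.

\begin{thm}\label{intgroup}
Let $G$ be a group with $\hd_\Lambda G<\infty$. Let $M$ be a
$\Lambda G$-bimodule that is flat as a left module and on which
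$\Lambda$ acts centrally. Then
\[
NK_n(\Lambda G;M)=0\qquad\text{for all }n\in\bZ.
\]
Moreover, $K(\Lambda G)\to KH(\Lambda G)$ is a weak equivalence.
\end{thm}

The corresponding statement for Waldhausen's groups takes the following
form. It places no hypothesis on the vertex groups.

\begin{thm}\label{intmv}
Let $C$ be a group with $\hd_\Lambda C<\infty$. For every amalgamated
product $A*_CB$ and every HNN extension $A*_C$ along injections of $C$,
the sequences
\begin{gather*}
K(\Lambda C)\to K(\Lambda A)\vee K(\Lambda B)\to K(\Lambda[A*_CB]),\\
K(\Lambda C)\to K(\Lambda A)\to K(\Lambda[A*_C])
\end{gather*}
are homotopy cofibration sequences. In each, the first map is the
difference of the maps induced by the two injections.
\end{thm}

Let $\aW$ be the smallest class of groups that contains the trivial
group and is closed under the following operations: amalgamated products
and HNN extensions with vertex and edge groups in $\aW$, and directed
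unions of groups of uniformly bounded homological dimension.

\begin{thm}\label{intwh}
For every $G$ in $\aW$, the assembly map
$BG_+\wedge K(\Lambda)\to K(\Lambda G)$ is a weak equivalence. In
particular, $Wh(G)$, $\tK_0(\bZ G)$, and $K_n(\bZ G)$ for $n<0$ all
vanish.
\end{thm}

The class $\aW$ contains all poly-free groups; the normally poly-free
case is covered by work of Br\"uck, Kielak, and Wu \cite{BKW}. It also
contains the fundamental groups of the Haken $n$-manifolds of Foozwell
and Rubinstein \cite{FR}, in every dimension.

Theorem~\ref{intgroup} is a special case of a result about algebras. For
a flat $\Lambda$-algebra $R$, the \term{Hochschild dimension} will mean
the flat dimension of $R$ over $R\otimes_\Lambda R^{\mathrm{op}}$.

\begin{thm}\label{intalg}
Let $R$ be a flat $\Lambda$-algebra of finite Hochschild dimension. Then
$NK_*(R;M)=0$ for every left flat, $\Lambda$-central $R$-bimodule $M$.
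The maps $K(R)\to K(R[t_1,\dotsc,t_p])$ and $K(R)\to KH(R)$ are weak
equivalences.
\end{thm}

For arbitrary rings, Vogel's prediction is correct in high degrees and
incorrect in low degrees.

\begin{thm}\label{intring}
\begin{enumerate}
\item If $R$ has weak global dimension at most $d$, then $NK_n(R;M)=0$
for every left flat bimodule $M$ and every $n\geq d+4$.
\item There is a commutative $\bQ$-algebra $S$ of global dimension at
most $3$ with $NK_1(S)\neq0$.
\end{enumerate}
\end{thm}

One step of our method follows the proof by Blumberg and Mandell \cite{BM} of the
localization theorem for $THH$. They compute a triangulated quotient by
localizing representable modules, and they use the Dennis-Waldhausen
Morita argument to move a coefficient bimodule from one category to
another. We use the first idea to prove a result resembling the second for
$K$-theory (Theorem~\ref{thmcell}). It moves the effect of attaching a
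cell to a DG-ring back to the ground ring $R$, where it becomes the
$K$-theory of a more highly coconnective ring in one degree lower.
Iterating reduces high degrees to a question about $K_0$, which finite
flat dimension is enough to answer. To reach the remaining degrees we
replace $\Lambda$ by $\Lambda((z_1))\dotsb((z_j))$. This raises the
degree of a given class by $j$ and does not raise the bound on the
dimension.

Several of the ingredients have close antecedents. The cell attachment
sequence is a variant of the theorems of Land and Tamme on pullbacks and
pushouts \cite{LT1,LT2}. Burklund and Levy \cite{BuL} computed the
$K$-theory of coconnective rings over a regular coherent ring, and
coconnectivity estimates are central to Efimov's theorem of the heart
for $KH$ \cite{Efimov}. Those results start from a bounded
$t$-structure, which is not available on the perfect complexes
considered here. Shifting degrees with Laurent variables goes back to
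Bass.

The sections follow the order of the argument. Section~\ref{secloc}
reviews localization and states the criterion we use to recognize a
quotient. Section~\ref{seccell} proves the cell attachment theorem, and
Section~\ref{sechigh} applies it in high degrees. Section~\ref{secgen}
proves the general vanishing theorem, from which we deduce
Theorems~\ref{intgroup}--\ref{intalg} in Section~\ref{secappl}.
Section~\ref{secex} constructs the ring in Theorem~\ref{intring}.(ii).

\section{Review of localization for DG-categories}\label{secloc}

This section fixes notation and collects the formal properties of
$K$-theory that we need.

\begin{conv}
Complexes are graded cohomologically, and modules are right modules
unless we say otherwise. For a small DG-category $\Gamma$, we write
$h_x=\Gamma(-,x)$ for the representable modules, $D(\Gamma)$ for the
derived category, and $\Perf(\Gamma)$ for the thick subcategory
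generated by the $h_x$. We write $K(\Gamma)$ for the $K$-theory of
$\Perf(\Gamma)$ with its usual enhancement. A DG-ring is a DG-category
with one object.
\end{conv}

The functor $K$ preserves quasi-isomorphisms and filtered colimits of
DG-rings, and it satisfies the additivity theorem. It also satisfies
localization: if $\aZ$ is a thick subcategory of $\mathcal{B}$ and an
exact functor induces a fully faithful and cofinal functor
$\mathcal{B}/\aZ\to\mathcal{C}$, then
$K(\aZ)\to K(\mathcal{B})\to K(\mathcal{C})$ is a homotopy cofibration
sequence. See \cite{TT} and \cite[\S9]{BGT}. In particular, suppose that
the objects of $\Gamma$ are divided between two full subcategories
$\Gamma_1$ and $\Gamma_2$, with no nonzero maps from the first to the
second. Then the inclusions induce a weak equivalence
$K(\Gamma_1)\vee K(\Gamma_2)\simeq K(\Gamma)$.

In \cite[\S7]{BM}, the mapping objects of a quotient are identified with
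the values of the Bousfield localizations of the representable modules.
We use this in the following form. Write $\Loc(\aZ)$ for the localizing
subcategory generated by $\aZ$, and write $F_!$ and $F^*$ for derived
extension and restriction of scalars along a DG-functor $F$.

\begin{prop}\label{propcrit}
Let $F\colon\Gamma\to A$ be a DG-functor from a small DG-category to a
DG-ring. Let $\aZ\subset\Perf(\Gamma)$ be a thick subcategory, and let
$b$ be an object of $\Gamma$. Assume the following.
\begin{enumerate}
\item $F_!$ sends $\aZ$ to zero.
\item $\aZ$ and $h_b$ together generate $\Perf(\Gamma)$.
\item The cofiber of the unit $h_b\to F^*A$ lies in $\Loc(\aZ)$.
\end{enumerate}
Then $K(\aZ)\to K(\Gamma)\to K(A)$ is a homotopy cofibration sequence.
\end{prop}

\begin{proof}
By (i) and adjunction, $F^*A$ is right orthogonal to $\Loc(\aZ)$. By
(iii), it is the localization of $h_b$. The group of maps
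$h_b\to h_b[n]$ in $D(\Gamma)/\Loc(\aZ)$ is therefore
$H^n((F^*A)(b))=H^n(A)$, and this identification is induced by $F_!$.
The functor $\Perf(\Gamma)/\aZ\to D(\Gamma)/\Loc(\aZ)$ is fully faithful
by Neeman's theorem \cite[2.1]{Neeman}. Using (ii), we conclude that
$\Perf(\Gamma)/\aZ\to\Perf(A)$ is fully faithful. It is cofinal because
it sends $h_b$ to $A$.
\end{proof}

\section{The Morita argument for cell attachments}\label{seccell}

Fix a ring $R$. In this section, unadorned tensor products are over $R$.
We call a complex of $R$-bimodules $U$ \term{left flat} when
$(-)\otimes U$ preserves quasi-isomorphisms. This property passes to
summands, direct sums, and tensor products. It also passes from the
quotients of an exhaustive filtration $0=U_{-1}\subset U_0\subset\dotsb$
to the whole complex, provided that the filtration splits as a
filtration of graded bimodules. An \term{$R$-ring} is a DG-ring with a
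map of DG-rings from $R$.

\begin{defn}
Let $c\geq1$. An $R$-ring $E$ is \term{$c$-coconnective} if it is left
flat and $E=R\oplus\bar E$, where $\bar E$ is concentrated in degrees
$\geq c$. We write $\tK(E)$ for the cofiber of $K(R)\to K(E)$.
\end{defn}

Since $\bar E$ is a DG-ideal, $R$ is a retract of $E$ and
$K(E)\simeq K(R)\vee\tK(E)$.

Let $B$ be an $R$-ring, $U$ a complex of $R$-bimodules, and
$\phi\colon U\to B$ a bimodule map of degree one with $d\phi+\phi d=0$.
The $R$-ring obtained by \term{attaching the cell $U$} is the free
product of $B$ and $T_R(U)$ over $R$,
\[
B\langle U\rangle=\bigoplus_{m\geq0}B\otimes(U\otimes B)^{\otimes m},
\]
with the differential that extends that of $B$ and sends $u$ to
$du+\phi(u)$. It is left flat when $B$ and $U$ are.

\begin{thm}\label{thmcell}
Let $c\geq0$. Assume that $B$ and $U$ are left flat, with $B$
concentrated in degrees $\geq0$ and $U$ in degrees $\geq c$. Then
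$B^\sharp=R\oplus(U\otimes B)[-1]$ admits the structure of a
$(c+1)$-coconnective $R$-ring for which there is a homotopy cofibration
sequence
\[
\tK(B^\sharp)\to K(B)\to K(B\langle U\rangle).
\]
\end{thm}

When $\phi=0$, the ring $B\langle U\rangle$ is the tensor algebra over
$B$ on the bimodule $B\otimes(U\otimes B)$. The theorem exchanges this
bimodule for its cyclic rotation $(U\otimes B)\otimes_BB$ over $R$, as
the Dennis-Waldhausen Morita argument does for $THH$ \cite[\S6]{BM}. We
give the proof at the end of the section, after drawing two
consequences. The first is the case $B=R$, $U=M$, $\phi=0$.

\begin{cor}\label{cornil}
For a left flat bimodule $M$, we have
$NK_n(R;M)\cong\tK_{n-1}(R\oplus M[-1])$, where $R\oplus M[-1]$ is the
square-zero extension.
\end{cor}

\begin{cor}\label{corshift}
Let $c\geq1$ and $n\in\bZ$. If $\tK_{n-1}$ vanishes on all
$(c+1)$-coconnective $R$-rings, then $\tK_n$ vanishes on all
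$c$-coconnective $R$-rings.
\end{cor}

\begin{proof}
Let $E$ be $c$-coconnective. We resolve it by the cobar construction on
its bar construction,
\[
B_\infty=T_R\Big(\bigoplus_{j\geq1}U_j\Big),\qquad
U_j=(\bar E[1])^{\otimes j}[-1].
\]
The differential on $U_j$ is the signed sum of the internal
differential, the multiplication maps $U_j\to U_{j-1}$, and the
deconcatenation maps $U_j\to U_i\otimes U_{j-i}$.

The counit $B_\infty\to E$ is a quasi-isomorphism. To see this, filter
$B_\infty$ by the total number $m$ of factors of $\bar E$. The part with
$m\leq1$ maps isomorphically to $E$. For $m\geq2$, each of the $m-1$
gaps between adjacent factors is either cut or uncut. The $m$-th
quotient is thus a shift of the tensor product of $\bar E^{\otimes m}$
with $m-1$ copies of the contractible complex $\bZ\to\bZ$.

Let $B_j\subset B_\infty$ be the subring generated by
$R,U_1,\dotsc,U_j$. Then $B_0=R$ and $B_j=B_{j-1}\langle U_j\rangle$.
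The complex $U_j$ is left flat and lies in degrees
$\geq j(c-1)+1\geq c$. By Theorem~\ref{thmcell} and the hypothesis, each
map $K_n(B_{j-1})\to K_n(B_j)$ is surjective. Passing to the colimit
shows that $K_n(R)\to K_n(E)$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcell}]
Write $A=B\langle U\rangle$. Let $A_{\leq m}$ be the subcomplex spanned
by the terms with at most $m$ factors of $U$, let
$A_m=A_{\leq m}/A_{\leq m-1}$, and let $N=A_{\leq1}$. Define a
DG-category $\Gamma$ with two objects $a,b$ by
\[
\Gamma(a,a)=R,\qquad\Gamma(b,b)=B,\qquad\Gamma(b,a)=N,\qquad
\Gamma(a,b)=0,
\]
with composition given by multiplication in $A$. The maps to $A$ define
a DG-functor $F\colon\Gamma\to A$. The element $1\in N$ defines an
injection $h_b\to h_a$, whose cokernel $Z$ has values $Z(a)=R$ and
$Z(b)=U\otimes B$. Let $\aZ$ be the thick subcategory generated by $Z$.

Conditions (i) and (ii) of Proposition~\ref{propcrit} are immediate. For
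(iii), filter $F^*A$ by the submodules $L_m$ with
\[
L_m(a)=A_{\leq m-1},\qquad L_m(b)=A_{\leq m}.
\]
Then $L_0=h_b$, and multiplication gives isomorphisms
$A_m\otimes Z\cong L_{m+1}/L_m$. The values of $Z$ are left flat, so
$A_m\otimes Z$ is a derived tensor product and lies in $\Loc(\aZ)$. This
proves (iii), and we obtain a homotopy cofibration sequence
\[
K(\aZ)\to K(R)\vee K(B)\to K(A).
\]

Next we compute the endomorphisms of the generator of $\aZ$. The module
$Z[-1]$ has the cofibrant model $h_b\oplus sh_a$, where $s$ has degree
one and $d(x,sy)=(dx,s(x-dy))$. Its endomorphism ring $H$ consists of
the triples $(r,\beta,s\nu)$ with $r\in R$, $\beta\in B$, and
$\nu\in N$. The product and differential are
\begin{align*}
(r,\beta,s\nu)(r',\beta',s\nu')&=(rr',\ \beta\beta',\ s(r\nu'+\nu\beta')),\\
d(r,\beta,s\nu)&=(0,\ d\beta,\ s(\beta-r-d\nu)).
\end{align*}
Extend $\phi$ to $U\otimes B$ by $\phi(u\otimes\beta)=\phi(u)\beta$, so
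that $\phi(\nu)$ is the component of $d\nu$ in $B$. The displayed
formulas show that
\[
B^\sharp=\{(r,\ r+\phi(\nu),\ s\nu)\mid r\in R,\ \nu\in U\otimes B\}
\]
is a DG-subring of $H$. The projection of complexes
$H\to R\oplus s(N/B)$ has contractible kernel $B\oplus sB$ and restricts
to an isomorphism on $B^\sharp$. Hence $B^\sharp\to H$ is a
quasi-isomorphism, $B^\sharp$ is $(c+1)$-coconnective, and
$K(\aZ)\simeq K(B^\sharp)$.

By additivity, the composite $K(R)\to K(B^\sharp)\to K(R)\vee K(B)$ has
first component $-1$. Dividing the first two terms of the sequence by
this copy of $K(R)$ gives the sequence in the statement.
\end{proof}

\section{Coconnective rings and finite weak dimension}\label{sechigh}

Throughout this section, $R$ is a ring of weak global dimension at most
$d$. We prove the following theorem. Together with
Corollary~\ref{cornil}, it gives Theorem~\ref{intring}.(i).

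\begin{thm}\label{thmhigh}
If $E$ is a $1$-coconnective $R$-ring, then $\tK_n(E)=0$ for all
$n\geq d+3$.
\end{thm}

Applying Corollary~\ref{corshift} $n$ times reduces the theorem to the
vanishing of $\tK_0$ on $(n+1)$-coconnective $R$-rings. It therefore
suffices to prove the next proposition.

\begin{prop}\label{propzero}
If $E$ is a $c$-coconnective $R$-ring with $c\geq d+4$, then
$K_0(R)\to K_0(E)$ is surjective.
\end{prop}

We say that a perfect complex of $R$-modules \term{lies in} an interval
if it is represented by a bounded complex of finitely generated
projective modules concentrated in those degrees. Over a regular
coherent ring, one could prove the proposition using Postnikov towers.
The following lemma, proved at the end of the section, takes their
place.

\begin{lem}\label{lemcut}
Let $P$ be a perfect complex that lies in $[a,b]$. There is a
distinguished triangle $Y\to P\to W\to Y[1]$ of perfect complexes in
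which $Y$ lies in $[a,a+d+2]$ and $W$ lies in $[a+1,b]$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{propzero}]
Let $X$ be a perfect $E$-module, and suppose that $P=X\Lot_ER$ lies in
$[a,b]$. The fiber of $X\to P$ is $J=X\Lot_E\bar E$. We claim that the
cohomology of $J$ is concentrated in degrees $\geq a+c$.

Filter $\bar E$ by the DG-ideals $E^{\geq m}$ for $m\geq c$. The ring
$E$ acts on the quotient $E^m[-m]$ through $R$. Hence
$X\Lot_EE^m[-m]\simeq P\otimes_RE^m[-m]$, which has cohomology in
degrees $\geq a+m$. Since $X$ is a retract of a finite cell module,
there is also a constant $k$ such that $X\Lot_EE^{\geq m}$ has
cohomology in degrees $\geq m-k$ for all $m$. Taking $m$ large proves
the claim. When $P=0$, the claim applies with every $a$ and shows that
$X=0$.

We now show by induction on $b-a$ that $[X]$ comes from $K_0(R)$. The
case $b<a$ has just been treated. Otherwise choose $Y\to P\to W$ as in
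Lemma~\ref{lemcut}. The obstruction to lifting $Y\to P$ to a map
$Y\to X$ in $D(R)$ is a map $Y\to J[1]$. This map is zero, because $Y$
lies in degrees $\leq a+d+2$ and $J[1]$ has cohomology in degrees
$\geq a+c-1\geq a+d+3$. A lift induces a map of perfect $E$-modules
$Y\Lot_RE\to X$, whose cofiber $X'$ satisfies $X'\Lot_ER\simeq W$. By
induction $[X']$ comes from $K_0(R)$, and hence so does
$[X]=[Y\Lot_RE]+[X']$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemcut}]
We first show that every map $f\colon Q\to M[-q]$ in $D(R)$, from a
perfect complex to a shifted module, factors through a perfect complex
that lies in $[q-d,q]$. Resolve $M[-q]$ by a complex $\Phi$ in degrees
$[q-d,q]$, with $\Phi^{q-d}$ flat and the other terms free. Take $Q$ to
be a bounded complex of finitely generated projectives, and represent
$f$ by a chain map $Q\to\Phi$.

The component of this map in degree $q-d$ factors through the finitely
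presented module $Q^{q-d}/dQ^{q-d-1}$. By Lazard's theorem
\cite{Lazard}, the resulting map to the flat module $\Phi^{q-d}$ factors
through a finitely generated free module $F^{q-d}$. For
$i=q-d+1,\dotsc,q$ in turn, choose a finitely generated free submodule
$F^i\subset\Phi^i$ containing the images of $F^{i-1}$ and $Q^i$. Then
$F$ is a complex, and the chain map factors as $Q\to F\to\Phi$.

Now put $j=a+d+2$. If $b\leq j$, take $Y=P$ and $W=0$. Otherwise, $P$ is
the fiber of the connecting map between its stupid truncations,
\[
\delta\colon P^{<j}\to P^{\geq j}[1].
\]
This map factors through $M[-(j-1)]$, where $M$ is the kernel of
$P^j\to P^{j+1}$. By the first part of the proof, $\delta$ factors as
$P^{<j}\to F\to P^{\geq j}[1]$ with $F$ lying in $[a+1,j-1]$. Let $Y$
and $W$ be the fibers of these two maps. They lie in $[a,j]$ and
$[a+1,b]$ respectively, and the octahedral axiom provides the triangle.
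\end{proof}

\section{The general vanishing theorem}\label{secgen}

We now remove the restriction on the degree in Theorem~\ref{thmhigh}.
Define rings of formal Laurent series by $\Lambda_0=\Lambda$ and
$\Lambda_j=\Lambda_{j-1}((z_j))$.

\begin{defn}
A $\Lambda$-algebra $R$ has \term{bounded dimension} if the weak global
dimensions of the rings $R\otimes_\Lambda\Lambda_j$, $j\geq0$, have a
common finite bound.
\end{defn}

\begin{thm}\label{thmgen}
Let $R$ be a $\Lambda$-algebra of bounded dimension, and let $E$ be a
$1$-coconnective $R$-ring in which $\Lambda$ is central. Then
$K(R)\to K(E)$ is a weak equivalence.
\end{thm}

The following proposition supplies the examples.

\begin{prop}\label{propdim}
A flat $\Lambda$-algebra of finite Hochschild dimension has bounded
dimension. This applies to $\Lambda G$ when $\hd_\Lambda G<\infty$.
\end{prop}

\begin{proof}
Let $r$ be the Krull dimension of $\Lambda$. The ring $\Lambda[[z]]$ is
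regular noetherian of dimension $r+1$, and $z$ lies in all of its
maximal ideals. Hence $\Lambda((z))$ is regular noetherian of dimension
at most $r$. By induction, each $\Lambda_j$ has global dimension at most
$r$.

Let $R$ be flat of Hochschild dimension $h$, and put
$R'=R\otimes_\Lambda\Lambda_j$. By base change, $R'$ is flat of
Hochschild dimension at most $h$ over $\Lambda_j$. Let $P$ and $Q$ be
free resolutions of a right $R'$-module $M$ and a left $R'$-module $N$.
Then $P\otimes_{\Lambda_j}Q$ is a complex of free modules over the
enveloping algebra $R'^{e}$. It computes $\Tor^{\Lambda_j}_*(M,N)$,
which vanishes above degree $r$. Since
\[
P\otimes_{R'}Q\cong(P\otimes_{\Lambda_j}Q)\otimes_{R'^{e}}R',
\]
we have $\Tor^{R'}_i(M,N)=0$ for $i>r+h$. This bound does not depend on
$j$.

For the last statement, the bimodule $\Lambda G$ is induced from the
trivial module along the diagonal $G\to G\times G$. Inducing a flat
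resolution shows that its flat dimension is at most $\hd_\Lambda G$.
\end{proof}

The proof of the theorem uses the Laurent series form of Bass'
fundamental theorem.

\begin{lem}\label{lemlaurent}
For a DG-algebra $E$ over $\Lambda$, the group $K_n(E)$ is a retract of
$K_{n+1}(E\otimes_\Lambda\Lambda((z)))$, naturally in $E$.
\end{lem}

\begin{proof}
Let $A$ be $\Lambda[z]$ or $\Lambda[[z]]$, and write
$E_A=E\otimes_\Lambda A$. Let $\aZ_A\subset\Perf(E_A)$ be the thick
subcategory generated by the cofiber of multiplication by $z$ on $E_A$.
Proposition~\ref{propcrit} gives a homotopy cofibration sequence
\[
K(\aZ_A)\to K(E_A)\to K(E_A[z^{-1}]).
\]
The sequence $0\to A\xrightarrow{z}A\to\Lambda\to0$ splits over
$\Lambda$. For both choices of $A$, reduction modulo $z$ therefore
identifies the endomorphism complex of the generator of $\aZ_A$ with
$E\oplus E[-1]$, up to quasi-isomorphism. It follows that
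$\aZ_{\Lambda[z]}\to\aZ_{\Lambda[[z]]}$ is an equivalence.

Now consider the composite
\begin{multline*}
K_n(E)\to K_{n+1}(E[z,z^{-1}])\to
K_{n+1}(E\otimes_\Lambda\Lambda((z)))\\
\xrightarrow{\partial}K_n(\aZ_{\Lambda[[z]]})\cong
K_n(\aZ_{\Lambda[z]})\to K_n(E).
\end{multline*}
The first map is multiplication by $z\in K_1(\bZ[z,z^{-1}])$, and the
last is restriction of scalars. By naturality of $\partial$, we may
compute the composite using the sequence for $A=\Lambda[z]$. That
sequence is paired with the corresponding one for $\bZ[z]$, so
$\partial(x\cdot z)=\pm x\cdot[\bZ[z]/z]$. Restriction of scalars sends
this class to $\pm x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmgen}]
Let $d$ bound the weak global dimensions of the rings
$R_j=R\otimes_\Lambda\Lambda_j$. The DG-ring
$E_j=E\otimes_\Lambda\Lambda_j$ is $R_j\otimes_RE$ as a left
$R_j$-module, so it is a $1$-coconnective $R_j$-ring. Given $n\in\bZ$,
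choose $j\geq0$ with $n+j\geq d+3$. Applying Lemma~\ref{lemlaurent} to
the map $R\to E$ and iterating shows that $\tK_n(E)$ is a retract of
$\tK_{n+j}(E_j)$. The latter group vanishes by Theorem~\ref{thmhigh}.
\end{proof}

\section{Applications of the general vanishing theorem}\label{secappl}

We begin with tensor algebras, and then turn to groups acting on trees.

\begin{proof}[Proof of Theorems~\ref{intgroup} and~\ref{intalg}]
By Proposition~\ref{propdim}, Theorem~\ref{intgroup} is a special case
of Theorem~\ref{intalg}, and the ring $R$ in the latter has bounded
dimension. Theorem~\ref{thmgen} applies to $E=R\oplus M[-1]$, so
Corollary~\ref{cornil} gives $NK_*(R;M)=0$.

Adjoining a central polynomial variable raises the Hochschild dimension
by at most one. Thus $NK_*(R[t_1,\dotsc,t_p])=0$ for all $p$, and each
map $K(R)\to K(R[t_1,\dotsc,t_p])$ is a weak equivalence. The spectrum
$KH(R)$ is the realization of a simplicial spectrum with these terms
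\cite{Weibel}, so $K(R)\simeq KH(R)$.
\end{proof}

For Theorem~\ref{intmv}, we use Proposition~\ref{propcrit} to derive the
form of Waldhausen's decomposition \cite{Wald} that we need.

\begin{proof}[Proof of Theorem~\ref{intmv}]
Let $G$ be the amalgamated product or HNN extension, and let $T$ be its
Bass-Serre tree. The action has no inversions and has one orbit of
edges. Fix an edge $e$ with stabilizer $C$ and endpoints $v_0,v_1$. For
cells $x,y$ of $T$, write $y\leq x$ if $y=x$ or $y$ is an endpoint of
$x$. Let $\Gamma$ be the $\Lambda$-linear category whose objects are the
cells, with
\[
\Gamma(y,x)=\Lambda\{g\in G\mid gy\leq x\}
\]
and with composition given by multiplication. The inclusions define a
functor $F\colon\Gamma\to\Lambda G$.

For an edge $e'$ and an endpoint $v$ of $e'$, let
$Z_{v,e'}=h_{e'}/h_v$. Its value at $y$ has as a basis the elements $g$
for which $gy$ is either $e'$ or the other endpoint of $e'$. Each of
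these modules is isomorphic to $Z_0=Z_{v_0,e}$ or to $Z_1=Z_{v_1,e}$.
Let $\aZ$ be the thick subcategory they generate.

We check the conditions of Proposition~\ref{propcrit} with $b=v_0$.
Condition (i) is clear, and (ii) holds because $T$ is connected. For
(iii), let $T_m$ be the ball of radius $m$ about $v_0$, and filter
$F^*\Lambda G$ by the submodules
\[
L_m(y)=\Lambda\{g\mid gy\in T_m\}.
\]
Then $L_0=h_{v_0}$. Since $T$ is a tree, $L_{m+1}/L_m$ is the direct sum
of the modules $Z_{v,e'}$ with $v\in T_m$ and $e'\notin T_m$. We
therefore have a homotopy cofibration sequence
$K(\aZ)\to K(\Gamma)\to K(\Lambda G)$.

To compute $K(\aZ)$, represent $Z_i$ by the complex $h_{v_i}\to h_e$.
Since $\Gamma(e,v_j)=0$, the complex of maps from $Z_i$ to $Z_j$ is
\[
\Lambda C\oplus\Lambda\{g\mid gv_i=v_j\}\longrightarrow
\Lambda\{g\mid gv_i\in\{v_0,v_1\}\}
\]
in degrees $0$ and $1$, with differential the difference of the
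inclusions. The kernel is the diagonal copy of $\Lambda C$ if $i=j$, and
is zero otherwise. The image has the complement
\[
M_{ji}=\Lambda\{g\mid gv_i=v_{1-j},\ g\notin C\}.
\]
This is a $\Lambda C$-bimodule that is free on the left. Put
$R=\Lambda C\times\Lambda C$ and $M=\bigoplus M_{ji}$. We have exhibited
$R\oplus M[-1]$ as a quasi-isomorphic DG-subring of the endomorphism
ring of $Z_0\oplus Z_1$. The ring $R$ has bounded dimension because
$\Lambda C$ does. Theorem~\ref{thmgen} now gives
\[
K(\aZ)\simeq K(\Lambda C)\vee K(\Lambda C).
\]

Let $\aV\subset\Gamma$ be the full subcategory on the vertices. Then
$K(\Gamma)\simeq K(\Lambda C)\vee K(\aV)$. Here $K(\aV)$ is
$K(\Lambda A)\vee K(\Lambda B)$ for an amalgamated product and
$K(\Lambda A)$ for an HNN extension. Let
$\iota_i\colon K(\Lambda C)\to K(\aV)$ be induced by the inclusion of
$C$ in the stabilizer of $v_i$. By additivity, the map
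$K(\aZ)\to K(\Gamma)$ is $(1,-\iota_i)$ on the $i$-th summand.
Cancelling one copy of $K(\Lambda C)$ gives the sequence
\[
K(\Lambda C)\xrightarrow{\iota_0-\iota_1}K(\aV)\to K(\Lambda G).
\qedhere
\]
\end{proof}

The null-homotopy in this sequence is the expected one. The additivity
homotopy for the natural transformation $h_{v_i}\to h_e$ is carried by
$F_!$ to the homotopy induced by the natural isomorphism
$F_!h_{v_i}\cong F_!h_e$. The proof thus identifies $K(\Lambda G)$, by
the canonical map, with the homotopy colimit of $K(\Lambda[-])$ over the
graph of groups. The space $BG$ is the homotopy colimit of $B(-)$ over
the same graph of groups, and assembly is natural in functors and
natural isomorphisms of groupoids. We obtain the following corollary.

\begin{cor}\label{corass}
Let $G$ be an amalgamated product or HNN extension along a group $C$
with $\hd_\Lambda C<\infty$. If the assembly map with coefficients in
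$\Lambda$ is a weak equivalence for $C$ and for the vertex groups, then
it is a weak equivalence for $G$. In particular, if it is a weak
equivalence for $C$, then it is one for every semidirect product
$C\rtimes\bZ$.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{intwh}]
Consider the class of groups of finite homological dimension for which
assembly is a weak equivalence. It contains the trivial group. It is
closed under amalgamated products and HNN extensions, by
Corollary~\ref{corass} and the Mayer-Vietoris sequence in group
homology. It is closed under directed unions of uniformly bounded
homological dimension, because group homology and both sides of the
assembly map commute with such unions. It therefore contains $\aW$.

For $\Lambda=\bZ$, the source of the assembly map is connective, with
$\pi_0=\bZ$ and $\pi_1=\{\pm1\}\times G^{\mathrm{ab}}$. This gives the
last statement.
\end{proof}

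\section{Nil groups of rings of finite global dimension}\label{secex}

The proof of Theorem~\ref{thmgen} uses a bound on the dimension that
survives extension of scalars. In this section we show that a bound for
$R$ alone does not suffice. We construct a commutative ring of finite
global dimension with a nonzero nilpotent element, by adjoining the
factorizations that flatness of kernels requires.

\begin{lem}\label{lemforce}
Let $R$ be a commutative $\bQ$-algebra, and let $a,b,c$ be matrices over
$R$ with $ba=0$ and $cb=0$. There is a finitely generated commutative
$R$-algebra $R'\supset R$ with matrices $X,Y$ such that
\[
b=YX,\qquad Xa=0,\qquad cY=0.
\]
\end{lem}

\begin{proof}
Suppose that $b$ has size $m\times n$, and take $N>m+n$. Let $X$ and $Y$
be matrices of indeterminates of sizes $N\times n$ and $m\times N$. Let
$R'$ be the quotient of $R[X,Y]$ by the entries of $YX-b$, $Xa$, and
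$cY$. We construct an $R$-linear retraction $R'\to R$.

The group $GL_N$ acts by $X\mapsto gX$ and $Y\mapsto Yg^{-1}$. We use
the fundamental theorems of invariant theory \cite{Weyl}. They say that
the invariants of a family of vectors and covectors are generated by
their pairings, and that the pairings are algebraically independent when
there are at most $N$ vectors and $N$ covectors. In particular, the
invariants of $R[X,Y]$ form a polynomial ring $R[YX]$. Let $\rho$ be the
Reynolds operator, extended $R$-linearly from $\bQ$. Let
$\lambda\colon R[X,Y]\to R$ be $\rho$ followed by the substitution
$YX\mapsto b$. Then $\lambda(1)=1$. Since $\rho$ is linear over the
invariants, $\lambda$ kills the ideal generated by the entries of
$YX-b$.

Let $f\in R[X,Y]$, fix an index $i$, and introduce one more column
vector $x$ of indeterminates. The invariant $\rho(fx_i)$ is linear in
$x$, so it equals $uYx$ for some row vector $u$ over $R[YX]$.
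Substituting the $k$-th column of $Xa$ for $x$ is equivariant, and so
commutes with $\rho$. Hence $\rho(f\cdot(Xa)_{ik})=(uYXa)_k$. This maps
to zero in $R$ because $ba=0$. The same argument with an additional row
vector shows that $\lambda$ kills the ideal generated by the entries of
$cY$. Thus $\lambda$ descends to the required retraction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intring}.(ii)]
Let $S_0=\bQ[\epsilon]/(\epsilon^2)$. Given a countable ring $S_i$,
apply Lemma~\ref{lemforce} successively to all triples $(a,b,c)$ over
$S_i$ with $ba=0$ and $cb=0$. The union of the resulting rings is a
countable ring $S_{i+1}\supset S_i$. Let $S=\bigcup S_i$.

Let $c$ be a matrix over $S$. A finite family of elements of $\ker c$,
together with finitely many relations among them, is a pair of matrices
$b,a$ with $cb=0$ and $ba=0$. By construction $b=YX$, where the columns
of $Y$ lie in $\ker c$ and $Xa=0$. By the equational criterion,
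$\ker c$ is flat. Every finitely presented $S$-module therefore has flat
dimension at most $2$, and so $S$ has weak global dimension at most $2$.

A countably presented flat module has projective dimension at most one
\cite{Lazard}. Since $S$ is countable, every cyclic $S$-module has
projective dimension at most $3$. Hence $S$ has global dimension at most
$3$.

Finally, $\epsilon\neq0$ in $S$, so $1+\epsilon t$ is a unit of $S[t]$
that does not lie in $S$. Taking determinants shows that its class in
$K_1(S[t])$ does not come from $K_1(S)$. Thus $NK_1(S)\neq0$.
\end{proof}

\end{document}
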